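\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Reff}{R_{\mathrm{eff}}}
\newcommand{\dsp}{\dim_{\mathsf{sp}}}
\newcommand{\dcg}{\dim_{\mathsf{cg}}}
\newcommand{\dspo}{\overline{\dim}_{\mathsf{sp}}}
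\newcommand{\dspu}{\underline{\dim}_{\mathsf{sp}}}
\newcommand{\dcgo}{\overline{\dim}_{\mathsf{cg}}}
\newcommand{\dcgu}{\underline{\dim}_{\mathsf{cg}}}

\title{Conformal growth, vertex degrees, and\\ the Green function of uniform planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lee proved that the conformal growth exponent of a unimodular random graph bounds its spectral dimension when the degree of the root has moments of all orders. We find the optimal bound under a single moment of order $p>1$: the ratio of the two dimensions is at most $p/(p-1)$. We also remove the decomposability and second moment hypotheses from his recurrence criterion.

For the uniform infinite planar triangulation (UIPT) and quadrangulation (UIPQ), we show that unbounded degrees cost nothing. The return probability at time $2T$ is at least of order $1/T$, and the number of returns by time $T$ is at least of order $\log T$. The earlier bounds were $1/(T\log T)$ and $\log\log T$.

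We then prove a matching upper bound. In the UIPQ and the type~I UIPT, the Green function at time $T$ and the effective resistance to distance $T$ are of order exactly $\log T$. In particular, the UIPQ has spectral dimension two.
\end{abstract}

\tableofcontents

\section{Introduction}

Benjamini and Schramm \cite{BS01} showed that distributional limits of finite planar graphs of bounded degree are recurrent. The best known limits, the UIPT \cite{AS03} and the UIPQ \cite{Kri05}, have unbounded degrees, and their recurrence was settled later by Gurel-Gurevich and Nachmias \cite{GN13}. Lee \cite{Lee21} placed these results in a general framework. One reweights the vertices so that balls grow slowly, and deduces lower bounds on return probabilities.

The area of a weight counts every vertex once, whereas the Dirichlet energy counts every edge. The estimates of \cite{Lee21} must therefore pay for the possibility that the weight sits on vertices of large degree. We determine this cost in general, and show that for uniform planar maps it is only a constant. A separate argument shows that the resulting bound on the Green function has the right order.

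\subsection{Conformal growth and the spectral dimension}

A \emph{conformal weight} on a graph $G$ is a function $\omega:V(G)\to[0,\infty)$. It gives the edge $xy$ length $\len_\omega(xy)=\frac12(\omega(x)+\omega(y))$. Write $\dist_\omega$ for the path pseudometric and $B_\omega(x,R)$ for its closed balls. On a unimodular random graph $(G,\rho)$ we use only weights for which $(G,\omega,\rho)$ is unimodular, and call $\omega$ \emph{normalized} if $\E\,\omega(\rho)^2=1$. Let $p_T(x,y)$ be the heat kernel of simple random walk. Following \cite{Lee21}, define
\[
\dcgo(G,\rho)=\inf_{\omega}\limsup_{R\to\infty}\frac{\log\|\#B_\omega(\rho,R)\|_{L^\infty}}{\log R},
\qquad
\dspo(G)=\limsup_{T\to\infty}\frac{-2\log p_{2T}(\rho,\rho)}{\log T},
\]
where the infimum is over normalized weights. The lower exponents $\dcgu$ and $\dspu$ use $\liminf$ instead, and we drop the bar when upper and lower exponents agree.

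The main inequality of \cite[Thm.~1.2]{Lee21} bounds each spectral exponent by the corresponding growth exponent, provided all moments of $\deg(\rho)$ are finite. It is the limit $p\to\infty$ of the following.

\begin{theorem}\label{thm:spec}
Let $(G,\rho)$ be a unimodular random graph with $\E[\deg(\rho)^p]<\infty$ for some $p>1$. Then almost surely,
\[
\dspo(G)\le\frac{p}{p-1}\,\dcgo(G,\rho),\qquad \dspu(G)\le\frac{p}{p-1}\,\dcgu(G,\rho).
\]
For every $p>1$ the constant $p/(p-1)$ is optimal, even among distributional limits of finite simple planar graphs.
\end{theorem}

\subsection{Dimension two: the Green function}

One says that $(G,\rho)$ has \emph{gauged quadratic conformal growth} with constant $\kappa$ if, for each $R\ge1$, some normalized weight satisfies $\|\#B_\omega(\rho,R)\|_{L^\infty}\le\kappa R^2$. Let $\bar d(s)$ be the mean of $\deg(\rho)$ over the top $s$-fraction of its distribution, and put
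\[
\Gr_T=\sum_{t=0}^Tp_t(\rho,\rho),\qquad g(T)=\sum_{t=1}^T\frac1{t\,\bar d(1/t)}.
\]

\begin{theorem}\label{thm:green}
If $(G,\rho)$ is unimodular, $\E\deg(\rho)<\infty$, and $(G,\rho)$ has gauged quadratic conformal growth with constant $\kappa$, then
\[
\E\left[\frac{\deg(\rho)}{\Gr_T}\right]\lesssim\frac{\kappa}{g(T)}\qquad\forall T\ge2.
\]
In particular, $\limsup_T\Gr_T/g(T)>0$ almost surely, and $G$ is almost surely recurrent if $g(T)\to\infty$.
\end{theorem}

The last two conclusions are proved in \cite[Thms.~1.6 and 1.8]{Lee21} under the further assumptions that $G$ is uniformly decomposable and $\E[\deg(\rho)^2]<\infty$. The condition $g(T)\to\infty$ cannot be weakened \cite[\S4.3.1]{Lee21}.

\subsection{Sharp bounds for UIPT and UIPQ}

Triangulations of type I may have loops and multiple edges, those of type II have no loops, and those of type III are simple. In the UIPT and UIPQ, $\rho$ denotes the origin of the root edge.

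These maps have exponential degree tails, so $g(T)\asymp\log\log T$, and \cite[Thm.~1.7]{Lee21} gives return probabilities of order at least $1/(T\log T)$. The examples just cited show that tail information alone cannot yield a Green function of order $\log T$. Using uniformity of the map, we remove the loss.

\begin{theorem}\label{thm:lower}
Let $G$ be the UIPT of type I, II or III, or the UIPQ. For all $T\ge2$ and $\delta>0$,
\[
\Pr\left[p_{2T}(\rho,\rho)<\frac\delta T\right]\lesssim\sqrt\delta,\qquad \E\left[\frac1{\Gr_T}\right]\lesssim\frac1{\log T}.
\]
\end{theorem}

Let $\mathsf R_T$ be the effective resistance between $\rho$ and the set of vertices at graph distance more than $T$ from $\rho$.

\begin{theorem}\label{thm:upper}
Let $G$ be the UIPT of type I or the UIPQ. Then $\E\,\mathsf R_T\lesssim\log T$ for all $T\ge2$.
\end{theorem}

\begin{corollary}\label{cor:main}
In the type I UIPT and in the UIPQ, $\E\,\mathsf R_T\asymp\log T$, and the variables $\Gr_T/\log T$ and $\mathsf R_T/\log T$, $T\geq 2$, are tight in $(0,\infty)$. Moreover, $\dsp(G)=2$ almost surely.
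\end{corollary}

\noindent{\bf Splitting a vertex.}
To prove Theorem~\ref{thm:lower}, we take a weight of least area among those that spread the vertices out. Convexity shows that splitting a vertex in two cannot move much of the optimal weight away from that place. A vertex of degree $k$ can be split in about $k^2$ ways, while the places where a splitting can be undone number only about $k$ per vertex. Double counting then gives $\E[\deg(\rho)\omega(\rho)^2]\lesssim1$.

\medskip\noindent{\bf Twisting the layers.}
To prove Theorem~\ref{thm:upper}, we turn the map into a Riemann surface and cut it along the boundaries of the hulls around $\rho$. The layers are glued with uniformly random rotations. A suitable conformal modulus is a harmonic function of the complexified rotation, so its mean is at most a sum of contributions from single layers. The $r$th layer contributes $O(1/r)$.

\subsection{Discussion and related work}

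Gwynne and Miller \cite{GM21} bounded $\Gr_T$ and $\mathsf R_T$ above by a power of $\log T$ for the type II UIPT, by coupling it to a mated-CRT map. Together with \cite{Lee21}, this gives spectral dimension two for that model. They predicted the order $\log T$ for the maps they consider and proved it for mated-CRT maps. Their method does not cover the UIPQ, for which we know of no earlier proof that $\dsp=2$.

Recent preprints treat scaling limits of the walk on tree-weighted and FK--Ising maps \cite{Hol26,OAI26}, and of circle packings of uniform simple triangulations \cite{HWWM26}. We use neither these results nor Liouville quantum gravity.

\medskip\noindent{\bf Sources of the methods.}
Sections~\ref{sec:spec} and~\ref{sec:green} follow the program of \cite{Lee21}, with Ball's Markov type inequality \cite{Bal92} and a standard exponential partition of unity. The convex program in Section~\ref{sec:split} is a variant of the one in \cite{KLPT11}. Comparison by local modification is familiar from percolation \cite{AG91}. The Riemann surface of a random map was studied by Gill and Rohde \cite{GR13}, and the layer decomposition is due to Krikun \cite{Kri03,Kri05}. Holomorphic dependence on a complex twist is classical in Teichm\"uller theory; see \cite{McM98}. Our averaging lemma is an analogue of the Herman--Avila--Bochi formula for matrix products with rotations inserted \cite{Her83,AB02}.

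\medskip\noindent{\bf What remains open.}
Corollary~\ref{cor:main} asserts tightness. The prediction in \cite{GM21} asks for fixed constants with probability tending to one, which we do not prove. We also do not prove Theorem~\ref{thm:upper} for types II and III. Finally, we obtain $p_{2T}(\rho,\rho)\lesssim1/T$ only on average over dyadic times: Theorem~\ref{thm:upper} gives $\sum_{k\le m}2^k\,\E[p_{2^{k+1}}(\rho,\rho)/\deg(\rho)]\lesssim m$. At an individual time our upper bound loses a factor $\log T$.

\subsection{Preliminaries}

We write $A\lesssim B$ for $A\le CB$ with $C$ a universal constant, except in Section~\ref{sec:examples} and the proof of Theorem~\ref{thm:spec}, where $C$ may depend on the fixed data. The letters $C$ and $c$ denote positive constants.

Graphs are connected and locally finite, and may have loops and multiple edges. Degrees count half-edges, sums over $y\sim x$ range over the half-edges at $x$, and $\deg(S)=\sum_{x\in S}\deg(x)$. The walk $\{X_t\}$ starts at $\rho$. Its operator $P$ is self-adjoint for $\langle f,f'\rangle=\sum_x\deg(x)f(x)f'(x)$, and
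\[
\cE(f)=\sum_{xy\in E(G)}(f(x)-f(y))^2=\langle f,(I-P)f\rangle .
\]
The resistance $\Reff(A\leftrightarrow B)$ is the supremum of $1/\cE(f)$ over $f$ equal to $1$ on $A$ and $0$ on $B$. We use the standard facts that $p_{2T}(\rho,\rho)$ is non-increasing and that
\begin{equation}\label{eq:grres}
T\,p_{2T}(\rho,\rho)\le\Gr_{2T},\qquad \Gr_T\le\deg(\rho)\,\mathsf R_T .
\end{equation}

\noindent{\bf Unimodularity.}
A marked random rooted graph is unimodular if it obeys the Mass-Transport Principle $\E\sum_xF(\rho,x)=\E\sum_xF(x,\rho)$ for all nonnegative isomorphism-invariant $F$; see \cite{AL07}. A property that holds almost surely at $\rho$ then holds almost surely at every vertex. Several weights on one graph are coupled in a jointly unimodular way, as in \cite{Lee21}. We write $\Pr^*$ for the law biased by $\deg(\rho)$.

For a weight $\omega$ and $\beta>0$, define
\[
\cA_\omega(\beta)=\E\sum_{y\sim\rho}\min\{1,\beta\,\len_\omega(\rho y)\}^2 .
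\]
With $Y=\min\{1,\beta\omega\}^2$, each summand is at most $Y(\rho)+Y(y)$. Mass transport gives $\cA_\omega(\beta)\le2\,\E[\deg(\rho)Y(\rho)]$. If $0\le Y\le1$ and $\E Y(\rho)\le s\le 1$, then $\E[\deg(\rho)Y(\rho)]\le s\,\bar d(s)$. Hence
\begin{equation}\label{eq:area}
\cA_\omega(\beta)\le2\beta^2\,\E[\deg(\rho)\omega(\rho)^2],
\qquad\text{and}\qquad
\cA_\omega(\beta)\le2\beta^2\,\bar d(\beta^2)
\end{equation}
when, for the second bound, $\omega$ is normalized and $\beta\le1$.

\section{Conformal growth rates and return probabilities}\label{sec:spec}

\subsection{Confining the walk}

In the next two lemmas, $(G,\omega,\rho)$ is unimodular, $\E\deg(\rho)<\infty$, and almost surely $|B_\omega(x,R)|\le K$ for all $x$, where $K\ge2$. Put
\[
\eta=\Pr^*[\dist_\omega(X_0,X_T)>R].
\]

\begin{lemma}\label{lem:return}
For every $L\ge1$, we have $\Pr^*[p_{2T}(\rho,\rho)<1/(4LK)]\le1/L+2\eta$.
\end{lemma}

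\begin{proof}
Let $B=B_\omega(\rho,R)$. Reversibility and Cauchy--Schwarz give
\[
p_{2T}(\rho,\rho)\ge\sum_{y\in B}\frac{\deg(\rho)}{\deg(y)}\,p_T(\rho,y)^2\ge\frac{\deg(\rho)}{\deg(B)}\,p_T(\rho,B)^2 .
\]
By mass transport, $\E\deg(B)=\E[\deg(\rho)|B|]\le K\,\E\deg(\rho)$, so $\E^*[\deg(B)/\deg(\rho)]\le K$. Apply Markov's inequality to this ratio and to $1-p_T(\rho,B)$.
\end{proof}

\begin{lemma}\label{lem:confine}
With $\beta=2(\log K)/R$, we have $\eta\lesssim T\cA_\omega(\beta)$.
\end{lemma}

\begin{proof}
Define $\Psi(x)\in\ell^2(V(G))$ by $\Psi_z(x)=(e^{-\beta\,\dist_\omega(x,z)}-1/K)_+$. This vector is supported in $B_\omega(x,R/2)$ and has norm at least $1/2$. If $t=\dist_\omega(x,y)\le1/\beta$, then
\[
|\Psi_z(x)-\Psi_z(y)|\le2\beta t\,(\Psi_z(x)+1/K),
\]
and the left side is nonzero for at most $2K$ values of $z$. Thus $\|\Psi(x)-\Psi(y)\|\le2\beta t(\|\Psi(x)\|+1)\le6\beta t\|\Psi(x)\|$. The unit vectors $\Phi(x)=\Psi(x)/\|\Psi(x)\|$ therefore satisfy
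\[
\|\Phi(x)-\Phi(y)\|\le12\min\{1,\beta\,\dist_\omega(x,y)\}
\]
for all $x,y$, and they are orthogonal when $\dist_\omega(x,y)>R$.

Mass transport, exchanging the starting point with the coordinate $z$, gives
\[
\E\left[\deg(\rho)\|\Phi(X_T)-\Phi(\rho)\|^2\right]=2\,\E\langle\Phi_\rho,(I-P^T)\Phi_\rho\rangle .
\]
Since $1-\lambda^T\le T(1-\lambda)$ on $[-1,1]$, this is at most $T$ times its value at time one, hence at most $144\,T\cA_\omega(\beta)$. The left side is at least $2\eta$.
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem~\ref{thm:spec}]
Let $\tau=1-1/p$. H\"older's inequality gives $\bar d(s)\lesssim s^{-1/p}$, so by \eqref{eq:area}, $\cA_\omega(\beta)\lesssim\beta^{2\tau}$ for normalized $\omega$ and $\beta\le1$. Fix $d>0$ and $0<\e<\tau$. Suppose $R$ is large and $\|\#B_\omega(\rho,R)\|_{L^\infty}\le R^d$. The two lemmas, with $T=\lfloor R^{2\tau-\e}\rfloor$ and $L=R^\e$, give
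\[
\Pr^*\left[p_{2T}(\rho,\rho)<\tfrac14R^{-d-\e}\right]\lesssim R^{-\e}(\log R)^2 .
\]
If $d>\dcgu(G,\rho)$, this applies along some sequence of radii, which we may take to grow at least geometrically. Borel--Cantelli gives $\dspu(G)\le2(d+\e)/(2\tau-\e)$. If $d>\dcgo(G,\rho)$, it applies to $R=2^k$ for all large $k$, and monotonicity of $p_{2T}(\rho,\rho)$ gives the same bound on $\dspo(G)$. Now let $\e\to0$.
\end{proof}

\subsection{Optimality of the constant}\label{sec:examples}

We use the weighted canopy trees that appear as transient examples in \cite{GN13,Lee21}. Taking $s\downarrow p$ in the next lemma finishes the proof of Theorem~\ref{thm:spec}.

\begin{lemma}
For every $s>1$ there is a distributional limit of finite simple planar graphs with $\E[\deg(\rho)^p]<\infty$ for all $p<s$, with $\dcg=2$, and with $\dsp=2s/(s-1)$.
\end{lemma}

\begin{proof}
In a complete binary tree, measure height from the leaves. Replace each edge between heights $k-1$ and $k$ by $m_k=\lceil2^{k/s}\rceil$ parallel paths of length two. Since $\sum_k2^{-k}m_k<\infty$, these graphs have a distributional limit $(G,\rho)$. The root is a tree vertex of height $k$ with probability $\asymp2^{-k}$, which gives the moment condition.

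Let $\omega$ be proportional to $2^{k/2}/(k+1)$ on tree vertices of height $k$, zero elsewhere, and normalized. Given $R$, choose $k$ with $2^k=R^{2+o(1)}$ so that $\omega>2R$ at all heights at least $k$. A ball of radius $R$ is then a single vertex or avoids those heights, so it has $O(2^k)$ vertices. Hence $\dcgo\le2$.

Observed every two steps, the walk on tree vertices is the lazy walk $Q$ with conductances $m_k$. Fix a leaf $x$ and its ancestor $u$ at height $k$. Consider the functions that are supported on strict descendants of $u$ and sum to zero at every height. This space is $Q$-invariant, and $Q$ acts on it as the walk killed at $u$. The expected time to move from height $j-1$ to the parent is $O(2^j/m_j)$, so $u$ is reached from any descendant in expected time $O(2^{k(1-1/s)})$. The killed operator therefore has norm at most $1-c2^{-k(1-1/s)}$.

Let $f$ equal $2^{-k}$ on the leaves below $u$ and zero elsewhere. Then $\1_x-f$ lies in the invariant space, so
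\[
\|Q^t\1_x\|\le\|f\|+\|Q^t(\1_x-f)\|\lesssim2^{-k/2}+\exp\left(-ct2^{-k(1-1/s)}\right).
\]
Taking $t=\lceil k^22^{k(1-1/s)}\rceil$ gives $p_{4t}(x,x)\lesssim2^{-k}$. Thus $\dspu\ge2s/(s-1)$. The inequalities of Theorem~\ref{thm:spec}, with $p\uparrow s$, now force equality in both bounds.
\end{proof}

\section{Quadratic growth and the Green function}\label{sec:green}

Test functions built from different weights at different scales are nearly orthogonal in expectation. This is what makes random partitions unnecessary.

\begin{lemma}\label{lem:scales}
Let $(G,\omega_0,\dots,\omega_m,\rho)$ be unimodular, and let $a_0,\dots,a_m$ be finite numbers with $a_k\ge\E\deg(\rho)$. Suppose that
\[
\|\#B_{\omega_k}(\rho,2^k)\|_{L^\infty}\le\kappa4^k,\qquad \cA_{\omega_k}(2^{-k})\le2\cdot4^{-k}a_k\qquad(0\le k\le m).
\]
Then for $T\ge2\cdot4^m$, we have $\E[\deg(\rho)/\Gr_T]\lesssim\kappa/\sum_ka_k^{-1}$.
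\end{lemma}

\begin{proof}
Let $B_k=B_{\omega_k}(\rho,2^k)$ and $f_k=(1-2^{-k}\dist_{\omega_k}(\rho,\cdot))_+$. For $j\le k$ put
\[
W_{jk}=\sum_{x\in B_j}\sum_{y\sim x}\min\{1,2^{-k}\len_{\omega_k}(xy)\}^2 .
\]
Mass transport gives $\E W_{jk}\le\kappa4^j\cA_{\omega_k}(2^{-k})\le2\kappa4^{j-k}a_k$. Every edge on which $f_j$ varies has an endpoint in $B_j$. So Cauchy--Schwarz bounds the associated bilinear form:
\[
\E\,\cE(f_j,f_k)\le\E\sqrt{W_{jj}W_{jk}}\le2\kappa2^{j-k}\sqrt{a_ja_k}.
\]
Also $\E\langle f_k,f_k\rangle\le\E\deg(B_k)\le\kappa4^ka_k$. With $N=4^m$, this gives $\E\langle f_j,f_k\rangle/N\le\kappa2^{j-k}\sqrt{a_ja_k}$.

Let $t_k=a_k^{-1}/\sum_ja_j^{-1}$ and $f=\sum_kt_kf_k$. Then $f(\rho)=1$ and
\[
\E\left[\cE(f)+\frac{\langle f,f\rangle}N\right]\le3\kappa\sum_{j,k}2^{-|j-k|}t_jt_k\sqrt{a_ja_k}\le9\kappa\sum_kt_k^2a_k=\frac{9\kappa}{\sum_ka_k^{-1}}.
\]
Finally, $\sum_{t=0}^{2N}\lambda^t\gtrsim(1-\lambda+1/N)^{-1}$ on $[-1,1]$. By the spectral theorem and Cauchy--Schwarz,
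\[
\deg(\rho)\,\Gr_{2N}\gtrsim\langle\1_\rho,(I-P+1/N)^{-1}\1_\rho\rangle\ge\frac{\langle\1_\rho,f\rangle^2}{\cE(f)+\langle f,f\rangle/N}.
\]
Since $\langle\1_\rho,f\rangle=\deg(\rho)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:green}]
Choose $m$ with $2\cdot4^m\le T<8\cdot4^m$. By \eqref{eq:area}, Lemma~\ref{lem:scales} applies with $a_k=\bar d(4^{-k})$. Monotonicity of $\bar d$ gives $g(T)\lesssim\sum_{k\le m}a_k^{-1}$, which proves the inequality. By Fatou's lemma, $\liminf_Tg(T)/\Gr_T$ is almost surely finite, and the other assertions follow.
\end{proof}

\section{Extremal weights on uniform maps}\label{sec:split}

Fix one of the four classes in Theorem~\ref{thm:lower}, and let $\cM_n$ be the set of its rooted maps with $n\ge4$ vertices. In each class $|\cM_n|\sim c\,\lambda^nn^{-5/2}$ for some $\lambda$, so
\begin{equation}\label{eq:ratio}
|\cM_{n+1}|\lesssim|\cM_n|.
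\end{equation}
A uniform element of $\cM_n$ converges locally to the corresponding infinite map. For these facts see \cite{AS03,Kri05,CLG19}. If $M\in\cM_n$ is uniform and $\rho$ is a uniform vertex, then $(M,\rho)$ is unimodular with $\E\deg(\rho)\le6$, and $\Pr^*$ is the law of $M$ seen from the origin of its root edge.

\begin{theorem}\label{thm:weights}
For all $n\ge4$ and $R\ge1$, there is a unimodular weight $\omega$ on $(M,\rho)$ such that
\[
\max_x|B_\omega(x,R)|\lesssim R^2\quad\text{surely},\qquad \E[\deg(\rho)\,\omega(\rho)^2]\lesssim1 .
\]
\end{theorem}

We need two known facts about finite planar graphs. Loops and multiple edges affect neither of them.

\begin{theorem}[{\cite{KLPT11}; see \cite[\S2.3]{Lee21}}]\label{thm:klpt}
There is a constant $\kappa\ge1$ such that for every $R\ge1$, every $n$-vertex planar graph has a weight with $\sum_x\omega(x)^2\le n$ and $\max_x|B_\omega(x,R)|\le\kappa R^2$.
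\end{theorem}

\begin{theorem}[\cite{DLP13}]\label{thm:dlp}
Let $d$ be the path pseudometric of a finite planar graph with nonnegative edge lengths. Every stationary reversible Markov chain on its vertices satisfies $\E\,d(X_0,X_T)^2\lesssim T\,\E\,d(X_0,X_1)^2$.
\end{theorem}

\subsection{A convex program}

Fix $R\ge1$. For $U\subseteq V(M)$, let $\cP(M,U)$ be the set of weights $\omega$ such that
\[
\frac1{|S|}\sum_{y\in S}\dist_\omega(x,y)\ge\frac R2\qquad\text{for all }x\in U\text{ and all }S\subseteq U\text{ with }|S|\ge2\kappa R^2 .
\]
Distances are concave in $\omega$, so this set is closed and convex. It contains the weight of Theorem~\ref{thm:klpt}. Let $\omega_{M,U}$ be its unique element of least Euclidean norm. Then
\begin{equation}\label{eq:opt}
\sum_x\omega_{M,U}(x)^2\le n,\qquad |B_{\omega_{M,U}}(z,R/5)\cap U|<2\kappa R^2\quad\forall z\in V(M).
\end{equation}
The second bound holds because otherwise that intersection would violate the constraint. The purpose of the subset $U$ is to let us add a vertex without changing the list of constraints.

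\subsection{Splitting a vertex}

Let $e,e'$ be half-edges at a vertex $v$ that belong to different edges. Double these two edges, creating two digons. Then split $v$ into vertices $v_1,v_2$ so that the digons merge into one face of degree four, with $v_1$ and $v_2$ at opposite corners. We call this face the \emph{new quadrilateral}. For triangulations, also draw its diagonal $v_1v_2$. The labels $v_1,v_2$ are assigned using the orientation and the order of $e,e'$.

The operation creates no loop in a loopless map and no multiple edge in a simple map. All old faces survive, so we may keep the root, viewed as a marked side of a face. We obtain a map $M'\in\cM_{n+1}$. Identify $V(M)$ with $V(M')\setminus\{v_2\}$ by sending $v$ to $v_1$, so that $U$ is also a subset of $V(M')$.

\begin{lemma}\label{lem:stable}
Let $\omega=\omega_{M,U}$ and $\omega'=\omega_{M',U}$. Let $w$ be the sum of $\omega'$ over the four corners of the new quadrilateral. Then $\omega(v)\le4w$.
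\end{lemma}

\begin{proof}
Define $\tilde\omega$ on $M'$ by giving weight $\omega(v)$ to both $v_1$ and $v_2$, and copying $\omega$ elsewhere. Identifying $v_1$ with $v_2$ sends paths in $M'$ to paths in $M$ that are no longer. Hence $\tilde\omega\in\cP(M',U)$.

Define $\tilde\omega'$ on $M$ by giving weight $3w$ to $v$, and copying $\omega'$ elsewhere. An edge $vy$ of $M$ with $y\ne v$ lifts to an edge $v_iy$ of $M'$. Since $\dist_{\omega'}(v_1,v_2)\le w$ and $\omega'(v_i)\le w$,
\[
\dist_{\omega'}(v_1,y)\le w+\tfrac12(w+\omega'(y))=\len_{\tilde\omega'}(vy).
\]
Edges avoiding $v$ keep their lengths. So $\dist_{\tilde\omega'}\ge\dist_{\omega'}$ on $V(M)$, and $\tilde\omega'\in\cP(M,U)$.

Minimality gives $\omega\cdot(\tilde\omega'-\omega)\ge0$ and $\omega'\cdot(\tilde\omega-\omega')\ge0$ for the Euclidean inner product. Adding these,
\[
0\le-\sum_{x\ne v}(\omega(x)-\omega'(x))^2+\omega(v)(3w-\omega(v))+\sum_{i=1,2}\omega'(v_i)(\omega(v)-\omega'(v_i)).
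\]
As $\omega'(v_1)+\omega'(v_2)\le w$, this yields $\omega(v)^2\le4w\,\omega(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Choose $M\in\cM_n$ and $U\subseteq V(M)$ uniformly, and set
\[
m_j(n)=\E\left[\frac1n\sum_v\deg(v)^j\,\omega_{M,U}(v)^2\right].
\]
There are at least $\deg(v)(\deg(v)-2)$ admissible ordered pairs $(e,e')$ at $v$. Record with $M'$ the side $\sigma$ of the new quadrilateral that leaves $v_1$ along $e$. The map $(M,U,e,e')\mapsto(M',U,\sigma)$ is injective, since $\sigma$ locates the quadrilateral and tells us how to collapse it.

Each of the four corners of the quadrilateral is reached from $\sigma$ by a fixed sequence of steps around faces and across edges. These steps are bijections, so for a given $(M',U)$ the sum of $w^2$ over all possible $\sigma$ is at most $16\sum_u\deg(u)\,\omega_{M',U}(u)^2$. Lemma~\ref{lem:stable} and \eqref{eq:ratio} now give
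\[
m_2(n)-2m_1(n)\le Cm_1(n+1),
\]
with $C$ independent of $n$ and $R$.

By \eqref{eq:opt}, $m_0(n)\le1$, so Cauchy--Schwarz gives $m_1(n)^2\le m_2(n)$. If $m_1(n)\ge2C+2$ for some $n$, it follows that $m_1(n+1)\ge2m_1(n)$, and $m_1$ grows exponentially from then on. This is impossible, because degrees are at most $6n$ and so $m_1(n)\le6n$. Therefore $m_1(n)\le2C+2$ for every $n$.

Take $\omega=5(\omega_{M,U}+\omega_{M,V(M)\setminus U})$. By \eqref{eq:opt}, its balls of radius $R$ have fewer than $4\kappa R^2$ vertices, and $\E[\deg(\rho)\omega(\rho)^2]\le100\,m_1(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Work first with the uniform map in $\cM_n$. Given $L\ge1$, apply Theorem~\ref{thm:weights} with $R^2=LT$. Theorem~\ref{thm:dlp} gives
\[
\E^*\dist_\omega(X_0,X_T)^2\lesssim T\,\E^*\omega(\rho)^2\lesssim T,
\]
so $\eta\lesssim1/L$ in Lemma~\ref{lem:return}. That lemma yields $\Pr^*[p_{2T}(\rho,\rho)<c/(L^2T)]\lesssim1/L$. This is the first bound for $\delta\le c$, and for larger $\delta$ there is nothing to prove.

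Next use the weights of Theorem~\ref{thm:weights} for $R=1,2,\dots,2^m$, where $2\cdot4^m\le T<8\cdot4^m$. By \eqref{eq:area}, Lemma~\ref{lem:scales} applies with all $a_k$ equal to a constant. Thus $\E^*[1/\Gr_T]\lesssim1/\log T$.

Both bounds are uniform in $n$ and concern bounded functions of the ball of radius $T+1$ around the root. They pass to the local limit.
\end{proof}

\section{Twisting and the effective resistance}\label{sec:twist}

\subsection{The modulus of a tube}

A \emph{tube} is a compact, oriented, piecewise flat annulus $\Sigma$ whose lower and upper boundaries are parameterized by arclength, in the same direction, as $\R/\ell_-\Z$ and $\R/\ell_+\Z$. Attach the flat \emph{ends} $(\R/\ell_-\Z)\times(-\infty,0]$ and $(\R/\ell_+\Z)\times[0,\infty)$, with coordinate $z=x+iy$. The result $\hat\Sigma$ is conformally a sphere with two punctures. Let $\Phi:\hat\Sigma\to\C\setminus\{0\}$ be a conformal isomorphism sending the lower end to $0$. On the ends,
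\[
\Phi(z)=b_\pm\,e^{-2\pi iz/\ell_\pm}\left(1+O(e^{-2\pi|y|/\ell_\pm})\right)\qquad\text{as }y\to\pm\infty .
\]
Define
\[
\mu(\Sigma)=\frac1{2\pi}\log\left|\frac{b_+}{b_-}\right|.
\]

An \emph{angle function} is a continuous map $\psi:\hat\Sigma\to\R/\Z$, locally in $W^{1,2}$, of degree one on the boundary circles. Its energy is
\[
\cD(\psi)=\int_\Sigma|\nabla\psi|^2+\sum_\pm\int_{\text{end}_\pm}|\nabla(\psi-x/\ell_\pm)|^2 .
\]

\begin{lemma}\label{lem:var}
We have $\mu(\Sigma)=\min_\psi\cD(\psi)$, attained at $\psi_0=-\frac1{2\pi}\arg\Phi$. If a Lipschitz function $F$ on $\Sigma$ equals $1$ on the lower boundary and $0$ on the upper boundary, then $\mu(\Sigma)\int_\Sigma|\nabla F|^2\ge1$.
\end{lemma}

\begin{proof}
On a flat cylinder of height $H$ and circumference $\ell$, a function $\psi$ of degree one satisfies
\begin{equation}\label{eq:cyl}
\int|\nabla\psi|^2=\frac H\ell+\int|\nabla(\psi-x/\ell)|^2 .
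\end{equation}
Truncate the ends at heights $\pm H$. By conformal invariance, $\int|\nabla\psi_0|^2$ over the truncated surface equals $\mu(\Sigma)+H/\ell_-+H/\ell_++o(1)$. So $\cD(\psi_0)=\mu(\Sigma)$.

Any other angle function of finite energy is $\psi_0+u$ with $u$ real-valued and of finite Dirichlet integral. Since $\psi_0$ is harmonic, the cross term on the truncated surface is a boundary integral of $u\,\partial_y\psi_0$. It tends to zero, because $\partial_y\psi_0$ decays exponentially while the $L^2$ norm of $u$ on the boundary is $O(\sqrt H)$. Thus $\cD(\psi_0+u)=\mu(\Sigma)+\int|\nabla u|^2$.

For the last claim, Stokes' theorem gives $|\int_\Sigma dF\wedge d\psi_0|=1$. Now apply Cauchy--Schwarz.
\end{proof}

Suppose the upper boundary of $\Sigma_1$ and the lower boundary of $\Sigma_2$ both have length $\ell$. For $\tau=t+ih$ with $h>0$, form a tube $\Sigma(\tau)$ by placing the cylinder $(\R/\ell\Z)\times[0,h]$ between them. The boundary point $x$ of $\Sigma_1$ is glued to $(x,0)$, and the boundary point $x$ of $\Sigma_2$ is glued to $(x+t,h)$.

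\begin{lemma}[Averaging over the twist]\label{lem:twist}
For every $h>0$,
\[
\frac1\ell\int_0^\ell\mu(\Sigma(t+ih))\,dt\le\mu(\Sigma_1)+\mu(\Sigma_2)+\frac h\ell .
\]
\end{lemma}

\begin{proof}
Fix $\tau_0=t_0+ih_0$. Map $\hat\Sigma(\tau_0)$ to $\hat\Sigma(\tau)$ by $z\mapsto z+(\tau-\tau_0)\operatorname{Im}(z)/h_0$ on the inserted cylinder, and by the identity elsewhere. This map is quasiconformal. Its Beltrami coefficient is $(\tau_0-\tau)/(\tau-\bar\tau_0)$ on the cylinder and zero elsewhere, so it is holomorphic in $\tau$.

By the Ahlfors--Bers theorem \cite{AhB60}, the solution of the corresponding Beltrami equation on the sphere that fixes $0,1,\infty$ depends holomorphically on $\tau$. It is conformal near $0$ and $\infty$, so its leading coefficients there are holomorphic in $\tau$ and nonzero. Hence so is $b_+/b_-$, and $\mu(\Sigma(\tau))$ is harmonic in the upper half-plane. It is also $\ell$-periodic in $t$. Its mean over $t$ is therefore an affine function $\alpha+\beta h$.

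By Lemma~\ref{lem:var} and \eqref{eq:cyl}, $\mu(\Sigma(\tau))\ge h/\ell$, so $\beta\ge1/\ell$. For the other direction, take the optimal angle functions of $\Sigma_1$ and $\Sigma_2$. Near the middle of a long inserted cylinder, each equals $x/\ell$ plus a constant, up to an error that is exponentially small together with its gradient. Match the constants and patch the two functions with a cutoff on a band of height one. This gives
\[
\mu(\Sigma(t+ih))\le\mu(\Sigma_1)+\mu(\Sigma_2)+h/\ell+o(1)\qquad\text{as }h\to\infty,
\]
uniformly in $t$. Thus $\beta=1/\ell$ and $\alpha\le\mu(\Sigma_1)+\mu(\Sigma_2)$.
\end{proof}

\subsection{The skeleton decomposition}

From now on $G$ is the type I UIPT or the UIPQ. We use Krikun's decomposition in the form given in \cite[\S2]{CLG19} and \cite[\S2]{LGL19}.

\begin{theorem}[\cite{Kri03,Kri05,CLG19,LGL19}]\label{thm:skel}
Double the root edge and insert a loop $C_0$ at $\rho$. In the UIPQ, also add at most one diagonal to each face. One can do this so that there are nested, disjoint simple cycles $C_0,C_1,\dots$, with every vertex of $C_r$ at distance $r$ from $\rho$ in $G$, and with the following properties.
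\begin{enumerate}
\item The layer between $C_{r-1}$ and $C_r$ consists of $|C_r|$ triangles alternating with $|C_r|$ \emph{slots}. Each triangle has its base on $C_r$ and its apex on $C_{r-1}$. The slot preceding the $i$th triangle is a polygon bounded by two sides of the neighboring triangles and $\xi_i\ge0$ consecutive edges of $C_{r-1}$. It is filled with faces of degree three or four, or, possibly when $\xi_i=0$, by gluing its two sides together.
\item Declare these $\xi_i$ edges to be the children of the $i$th edge of $C_r$. For each $b\geq 1$, the edges of $C_b,\dots,C_0$ then form a plane forest, whose trees we list from a uniformly random edge of $C_b$. A forest of height $b$ with $q$ trees and exactly one vertex in generation $b$ has probability
\[
\gamma_q\prod_v\theta(\xi_v),\qquad\text{where }\gamma_q\lesssim q^{-1/2}.
\]
The product is over vertices in generations $0,\dots,b-1$, and $\xi_v$ is the number of children of $v$. Given the forest, the slots are filled independently, with laws depending only on $\xi_v$.
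\item The distribution $\theta$ has mean one and $\theta(k)\lesssim k^{-5/2}$. The Galton--Watson process $Y_r$ with offspring law $\theta$ and $Y_0=1$ satisfies, for the UIPT and UIPQ respectively,
\[
\E\,s^{Y_r}=1-\left(r+\frac1{\sqrt{1-s}}\right)^{-2},\qquad
\E\,s^{Y_r}=1-8\left(\Big(2r+\sqrt{\tfrac{9-s}{1-s}}\Big)^2-1\right)^{-1}.
\]
\end{enumerate}
\end{theorem}

We record two consequences. First, cyclically permuting the subtrees rooted at the edges of $C_r$, together with their fillings, preserves the law in (2). On the map, this operation cuts along $C_r$ and reglues with a rotation by one edge. So the law of the region inside $C_b$ is invariant under rotations along each $C_r$ with $1\le r<b$.

Second, (3) gives $\Pr[Y_r>0]\gtrsim r^{-2}$ and $\Pr[Y_r=1]\lesssim r^{-3}$. The process started from $\ell$ particles therefore has exactly one particle at time $r-1$ with probability $\lesssim\ell r^{-3}e^{-c\ell/r^2}$, for $r\ge2$. By (2) with $b=r$, the probability that the $r$th layer has the sequence $(\xi_1,\dots,\xi_q)$ is
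\begin{equation}\label{eq:layerlaw}
\lesssim q^{-1/2}\,\ell\,r^{-3}e^{-c\ell/r^2}\prod_{i=1}^q\theta(\xi_i),\qquad\text{where }\ell=\xi_1+\dots+\xi_q .
\end{equation}

\noindent{\bf From layers to tubes.}
Make each face of the $r$th layer a regular polygon with unit sides. Cut out the filling of each slot and reattach it through a \emph{collar}, a flat cylinder of height one and circumference $\xi_i+2$. Call the resulting tube $\Sigma_r$.

\begin{lemma}\label{lem:sum}
For $b\ge2$,
\[
\E\,\Reff(C_1\leftrightarrow C_b)\lesssim\sum_{r=2}^b\E\left[\mu(\Sigma_r)+\frac1{|C_r|}\right].
\]
\end{lemma}

\begin{proof}
Stack $\Sigma_2,\dots,\Sigma_b$, inserting a cylinder of height one along each of $C_2,\dots,C_{b-1}$. Use the gluing prescribed by $G$, followed by independent uniform twists $s_r\in[0,1)$. Call this tube $\Sigma$.

Let $f$ be a function on $V(G)$ equal to $1$ on $C_1$ and $0$ on $C_b$. Extend it to $F$ on $\Sigma$ as follows. Interpolate linearly along edges. In each face, cone off to the mean of the corner values at the center. Make $F$ constant along the normal segments of each collar, and along the segments from $(x,0)$ to $(x+s_r,1)$ in the inserted cylinders.

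The Dirichlet integral over each piece is at most a constant times the sum of the squared increments of $f$ along its boundary edges. Each edge is used a bounded number of times, and the increment along an added diagonal is controlled by two sides of its face. Thus $\int|\nabla F|^2\lesssim\cE(f)$. Lemma~\ref{lem:var} gives $\Reff(C_1\leftrightarrow C_b)\lesssim\mu(\Sigma)$.

By rotation invariance, adding an independent uniform integer modulo $|C_r|$ to each $s_r$ does not change $\E\,\mu(\Sigma)$. So we may take the twists to be independent and uniform on $\R/|C_r|\Z$, given the map. Apply Lemma~\ref{lem:twist} to them one at a time, starting from the top.
\end{proof}

\subsection{The modulus of one layer}

Consider a layer with sequence $(\xi_1,\dots,\xi_q)$ and lower boundary length $\ell\ge1$. Extend the sequence periodically and define $S_i$, $i\in\Z$, by $S_0=0$ and $S_i-S_{i-1}=\xi_i$. The $i$th slot lies above $[S_{i-1},S_i]$. If $w_i$ is its top vertex, the $i$th triangle has corners $w_i,w_{i+1},S_i$.

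Let $L_x=\#\{i:S_i=x\}$, and let $\nu$ be the probability measure on $\R/\ell\Z$ with density $L_x/q$ on $[x-1,x]$. Put
\[
\phi(u)=-\log|2\sin\pi u|=\sum_{n\ge1}\frac{\cos2\pi nu}n,\qquad
J=\iint\phi\Big(\frac{x-x'}\ell\Big)\,d\nu(x)\,d\nu(x'),
\]
and
\[
W=J+\frac1{q^2}\sum_{x\in\Z/\ell\Z}L_x^3 .
\]
In terms of Fourier coefficients, $J=\sum_{n\ge1}|\hat\nu(n)|^2/n\ge0$. Also $W\ge1/q$.

\begin{lemma}\label{lem:layer}
The tube of this layer satisfies $\mu\lesssim W$.
\end{lemma}

\begin{proof}
We construct an angle function. Put $\psi(w_i)=(i-1)/q$, and put $\psi(x)=\max\{i:S_i\le x\}/q$ at integer points of the lower boundary. Interpolate linearly on the boundary edges and on the $q$ triangles. The energy of the $i$th triangle is $O(L_{S_i}^2/q^2)$.

At the boundary vertices of the $i$th slot, $\psi$ equals $(i-1)/q$, except at $S_i$, where it is larger by at most $L_{S_i}/q$. Set $\psi=(i-1)/q$ on the whole filling and interpolate linearly across the collar. This also costs $O(L_{S_i}^2/q^2)$. Summing over $i$ gives $O(q^{-2}\sum_xL_x^3)$.

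On the upper boundary $\psi-x/q$ is constant, so the upper end costs nothing. On the lower boundary, $\psi-x/\ell$ has derivative $\nu-1/\ell$, so its $n$th Fourier coefficient has absolute value $|\hat\nu(n)|/(2\pi|n|)$. Its bounded harmonic extension to the lower end has energy
\[
2\pi\sum_{n\ne0}|n|\,\frac{|\hat\nu(n)|^2}{4\pi^2n^2}=\frac J\pi .
\]
Now use Lemma~\ref{lem:var}.
\end{proof}

For the next lemma, fix $q\ge1$ and let $\xi_1,\dots,\xi_q$ be independent with law $\theta$. Write $\Et[X]=\E[(\ell/q)X]$. This defines a probability measure under which $\ell\ge1$ and the $\xi_i$ are exchangeable.

\begin{lemma}\label{lem:iid}
We have $\Et\,W\lesssim q^{-1/2}$. Moreover, $W\lesssim q+\log\ell$ whenever $\ell\ge1$.
\end{lemma}

\begin{proof}
We use three facts, for $0\le k\le q$. Let $\Lambda(y)=\min\{y^2,|y|^{5/4}\}$, and note that $\Lambda(y+y')\lesssim\Lambda(y)+\Lambda(y')$.
\begin{enumerate}
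\item[(a)] $\Pr[S_k\le k/2]\le e^{-ck}$. This is Chernoff's bound for nonnegative variables.
\item[(b)] $\E\Lambda((S_k-k)/m)\lesssim km^{-3/2}$ for $m\ge1$. To see this, split each $\xi_i$ according to whether it exceeds $m$, and center both parts. The sum of the small parts has variance $O(km^{1/2})$. The sum of the large parts has absolute moment of order $5/4$ at most $O(km^{-1/4})$, by the von Bahr--Esseen inequality \cite{BE65}.
\item[(c)] $\Et\,\varphi(S_k)\le\E\,\varphi(S_k)$ for non-increasing $\varphi$. This holds because $\E[\ell/q\mid S_k]$ is increasing in $S_k$.
\end{enumerate}

\noindent\emph{The multiplicities.} Counting pairs within each run of equal values gives
\[
\sum_xL_x^3\lesssim\sum_{i=1}^q\sum_{k=0}^{q-1}(k+1)\1_{\{S_{i+k}=S_i\}} .
\]
By (c), $\Et\1_{\{S_k=0\}}\le\theta(0)^k$. So the second term of $W$ has $\Et$-mean $O(1/q)$. It is always at most $q$.

\medskip\noindent\emph{The kernel.} Let $\zeta$ be the difference of two independent uniform variables on $[0,1]$, and set $K(m)=\E_\zeta\,\phi((m+\zeta)/\ell)$. Then
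\[
J=\frac1{q^2}\sum_{i=1}^q\sum_{k=0}^{q-1}K(S_{i+k}-S_i),\qquad\text{so}\qquad \Et J=\frac1q\sum_{k=0}^{q-1}\Et K(S_k).
\]
Write $\phi(u)=-\log|u|-\log|1-u|+\chi(u)$, where $\chi$ is smooth on $[-1/2,3/2]$. For integers $m\ge0$ we have $\E_\zeta\log|m+\zeta|\ge\log(m+1)-C/(m+1)$. Hence for $0\le m\le\ell$,
\begin{equation}\label{eq:kernel}
K(m)\le\log\frac\ell{m+1}+\log\frac\ell{\ell-m+1}+\chi\Big(\frac m\ell\Big)+\frac C{m+1}+\frac C{\ell-m+1}.
\end{equation}
(When $\ell=1$ this holds because $K=0$.) In particular $J\lesssim1+\log\ell$, which gives the second assertion of the lemma.

\medskip\noindent\emph{Expectations.} Since $x\log x-x+1\lesssim\Lambda(x-1)$ for $x\ge0$, (b) gives
\[
\Et\log(\ell/q)\lesssim q^{-1/2}.
\]
Let $Z=(S_k+1)/(k+1)$, so that $\E Z=1$. The function $Z-1-\log Z$ is $O(\Lambda(Z-1))$ when $Z\ge1/2$, and is at most $\log(k+1)$ otherwise. By (a), (b) and (c),
\[
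\Et[-\log Z]\le\E[Z-1-\log Z]\lesssim(k+1)^{-1/2},\qquad \Et\frac1{S_k+1}\lesssim\frac1{k+1}.
\]
The same bounds hold for $\ell-S_k$, with $q-k$ in place of $k$.

Given $\ell$, the mean of $S_k/\ell$ is $k/q$ by exchangeability. Taylor's theorem gives
\[
\Et\,\chi(S_k/\ell)\le\chi(k/q)+C\,\Et(S_k/\ell-k/q)^2 .
\]
Put $D=\frac{S_k-k}q-\frac kq\cdot\frac{\ell-q}q=\frac\ell q\big(\frac{S_k}\ell-\frac kq\big)$. Then
\[
\frac\ell q\Big(\frac{S_k}\ell-\frac kq\Big)^2\le\min\Big\{|D|,\frac q\ell D^2\Big\}\le2\Lambda(D)+\1_{\{\ell<q/2\}} .
\]
By (a) and (b), the Taylor error is $O(q^{-1/2})$.

Insert these estimates into \eqref{eq:kernel} and average over $k$:
\[
\Et J\le\frac1q\sum_{k=0}^{q-1}\left[\log\frac q{k+1}+\log\frac q{q-k+1}+\chi\Big(\frac kq\Big)\right]+O(q^{-1/2}).
\]
By monotonicity of the logarithm and smoothness of $\chi$, the average on the right is at most $\int_0^1\phi+O(1/q)$. Since $\int_0^1\phi=0$, the proof is complete.
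\end{proof}

\subsection{Proof of the resistance bound}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $r\ge2$. By Lemma~\ref{lem:layer} and \eqref{eq:layerlaw},
\[
\E\left[\mu(\Sigma_r)+\frac1{|C_r|}\right]\lesssim r^{-3}\sum_{q\ge1}q^{1/2}\,\Et\left[We^{-c\ell/r^2}\right].
\]
On $\{\ell\ge q/2\}$ use $\Et W\lesssim q^{-1/2}$. On $\{\ell<q/2\}$ use $W\lesssim q$ and fact (a). The right side is then
\[
\lesssim r^{-3}\sum_{q\ge1}\left(e^{-cq/(2r^2)}+q^{3/2}e^{-cq}\right)\lesssim\frac1r .
\]
Lemma~\ref{lem:sum} gives $\E\,\Reff(C_1\leftrightarrow C_{T+1})\lesssim\log T$.

Now let $f(\rho)=1$, with $f=0$ beyond distance $T$. If $\cE(f)\le1/4$, then $f\ge1/2$ at every neighbor of $\rho$. In that case $\min\{1,2f\}$ equals $1$ on $C_1$ and $0$ on $C_{T+1}$, and has energy at most $4\cE(f)$. Therefore $\mathsf R_T\le4+4\Reff(C_1\leftrightarrow C_{T+1})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
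Since $\deg(\rho)$ is finite, tightness follows from Theorems~\ref{thm:lower} and~\ref{thm:upper}, \eqref{eq:grres}, and Markov's inequality. Tightness in $(0,\infty)$ also gives $\E\,\mathsf R_T\gtrsim\log T$.

For $T=2^k$, the events $\{p_{2T}(\rho,\rho)<k^{-3}/T\}$ and $\{\mathsf R_{2T}>k^3\}$ have probabilities $O(k^{-3/2})$ and $O(k^{-2})$. By Borel--Cantelli, \eqref{eq:grres} and monotonicity, almost surely
\[
\frac1{T(\log T)^3}\lesssim p_{2T}(\rho,\rho)\lesssim\frac{\deg(\rho)(\log T)^3}T
\]
for all large $T$. Hence $\dsp(G)=2$.
\end{proof}

\end{document}
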